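\documentclass[letterpaper,10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathbb A}
\newcommand{\Aa}{\mathcal A}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathfrak E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bn}{\mathbf n}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Spec}{Spec}
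\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tr}{Tr}

\title{A mirror theorem for polyptych lattices via singular log Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Polyptych lattices enter algebraic geometry through algebras called detropicalizations. We prove that their strict duality is an instance of mirror symmetry: if $(\MM,\NN)$ is a strict dual pair, then the mirror algebra of any detropicalization of $\MM$ is a detropicalization of $\NN$. It follows that $\MM$ is detropicalizable if and only if $\NN$ is, that this does not depend on the ground field, and that both lattices then have detropicalizations over $\Z$ with non-negative structure constants. Detropicalizations are often singular. For the proof we therefore construct a finitely generated mirror algebra for singular affine log Calabi--Yau varieties containing a torus, in any characteristic. In characteristic zero we show that it is determined by counts of rational curves, which extends the Frobenius structure theorem of Keel and Yu to singular varieties.
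\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A polyptych lattice, in the sense of Escobar, Harada and Manon \cite{EHM1}, is a collection of lattices glued by piecewise-linear bijections. The theory is modelled on toric geometry. The character and cocharacter lattices of a torus are replaced by a strict dual pair $(\MM,\NN)$. The Laurent polynomial ring is replaced by a detropicalization $\Aa_\MM$, an algebra with a basis indexed by $\MM$ and valuations indexed by $\NN$. The compactifications and toric degenerations of \cite{EHM1} are all built from $\Aa_\MM$. Unlike a group algebra, however, $\Aa_\MM$ is not supplied by the lattice. It has been found family by family, as in \cite[Section 8]{EHM1} and \cite{FH}, and the detropicalization theorem for Gorenstein PL cone extensions \cite{EHM2} assumes that it has been found for both members of each input pair.

Mirror symmetry, one of the stated motivations of \cite{EHM1}, predicts more. According to Gross, Hacking and Keel \cite{GHK}, an affine log Calabi--Yau variety $U$ with maximal boundary has a mirror algebra, with a basis indexed by the tropical points of $U$ and a product governed by rational curves in $U$. This suggests that $\Aa_\NN$ can be constructed from the geometry of $\Spec\Aa_\MM$. For cluster varieties this is the subject of Fock--Goncharov duality \cite{FG,GHKK,CMMM}. We prove it for every strict dual pair. Below, ``based'' means equipped with a convex adapted basis; this is automatic for finitely generated algebras over an algebraically closed field (Lemma~\ref{lem:automatic}).

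\medskip
\noindent\textbf{Main Theorem.} (Theorem~\ref{thm:main})
Let $(\MM,\NN)$ be a strict dual pair of finite polyptych lattices. The mirror algebra of any based detropicalization of $\MM$ is a family of based detropicalizations of $\NN$. Consequently the following are equivalent:
\begin{itemize}
\item $\MM$ has a based detropicalization over some field;
\item $\NN$ has a based detropicalization over some field;
\item each of $\MM,\NN$ has a ring with non-negative integer structure constants which gives a based detropicalization over every field.
\end{itemize}
\medskip

The main difficulty is that a suitable mirror algebra was not available. Keel and Yu \cite{KY} treat smooth varieties in characteristic zero, whereas detropicalizations can have arbitrary Gorenstein toric singularities (Example~\ref{ex:cone}). The construction of Gross and Siebert \cite{GS} requires a log smooth pair. For canonical singularities, Keel, White and Yu \cite{KWY} pass to a resolution and obtain a formal family, which they conjecture to be algebraic and independent of the resolution. We work directly with the singular variety.

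\medskip
\noindent\textbf{Theorem.} (Theorems~\ref{thm:algebra} and~\ref{thm:frobenius})
Let $U$ be an affine variety over an algebraically closed field, containing an open torus $T$ of dimension $r$. Assume that no non-trivial toric valuation of $T$ has a center on $U$. This holds if $U$ has canonical singularities and the invariant volume form of $T$ extends to a volume form on the smooth locus of $U$. Then:
\begin{itemize}
\item there is a finitely generated commutative ring $R(U)$, free on a basis $\{\theta_n\}_{n\in\Z^r}$ over $\Z[q_E]$, with structure constants in $\Z_{\ge0}[q_E]$, where $E$ runs over the crepant divisors over $U\setminus T$;
\item in characteristic zero, the coefficient of $\theta_0$ in $\theta_{n_1}\cdots\theta_{n_k}$ counts the rational curves of generic modulus through a generic point of $U$ with contact orders $n_1,\dots,n_k$ at infinity, and these counts determine the product.
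\end{itemize}
\medskip

We define the product by letting two marked points of a curve collide and recording an intersection multiplicity. This is the fusion construction of Beilinson and Drinfeld, which was used to multiply Mirkovi\'c--Vilonen cycles in \cite{AK,BKK}. The closest earlier work is that of Budur \cite{Budur}, who obtains a mirror algebra of a smooth complex affine log Calabi--Yau variety by fusion in its loop space. Torus coordinates let us use explicit finite-dimensional varieties instead, and smoothness then plays no role. We also take from \cite{KY,KWY} the ideas that regular functions on $U$ filter the mirror algebra and that an open torus in $U$ degenerates it to a group algebra. For smooth upper Laurent phenomenon algebras, Fei \cite{Fei} computes the Keel--Yu counts from polynomial equations and, under a hypothesis on the seed, proves a reciprocity law related to our Main Theorem. We do not claim that every strict dual pair is detropicalizable, nor that $U$ is a fibre of its double mirror.

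The paper is organized as follows. Section~\ref{sec:prelim} finds tori in a detropicalization and describes crepant divisors. Section~\ref{sec:construction} constructs $R(U)$, and Section~\ref{sec:detrop} proves the Main Theorem. Section~\ref{sec:curves} relates $R(U)$ to curve counts. In Section~\ref{sec:examples} we compute the mirror of a Gorenstein PL cone extension and pose some questions.

\subsection*{Statement on AI Use.}
This manuscript, including its proofs, was produced by an AI system.

\section{Preliminaries and first results}\label{sec:prelim}

\subsection{Detropicalizations}

Let $(\MM,\NN)$ be a strict dual pair of finite polyptych lattices of rank $r$ over $\Z$, with pairing $\pr mn$. We need only the following two properties, which also hold with $\MM$ and $\NN$ interchanged; see \cite[Definitions 2.2, 2.4 and Lemmas 2.20--2.23]{EHM2}. Here $+_\gamma$ denotes addition in the chart $\gamma$.
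\begin{itemize}
\item[(D1)] The pairing extends to $\MM_\R\times\NN_\R$ and is continuous and positively homogeneous in each variable. For every chart $\gamma$ of $\NN$ we have $\pr m{n+_\gamma n'}\ge\pr mn+\pr m{n'}$.
\item[(D2)] The space $\MM_\R$ is covered by cones $C_\gamma$ indexed by the charts of $\NN$. Each $C_\gamma$ is a full-dimensional rational polyhedral cone in every chart of $\MM$, and all chart additions agree on it. The pairing gives an isomorphism of groups $(\NN,+_\gamma)\to\Hom(C_\gamma\cap\MM,\Z)$.
\end{itemize}
Writing $-_\gamma n$ for the negative of $n$ in the chart $\gamma$, we obtain
\begin{equation}\label{eq:negative}
\pr mn\le-\pr m{-_\gamma n},\quad\text{with equality if }m\in C_\gamma.
\end{equation}
Suppose that $\pr{m'}\cdot\ge\pr m\cdot$, and choose $\gamma$ with $m\in C_\gamma$. Then \eqref{eq:negative} gives the reverse inequality. Thus
\begin{equation}\label{eq:rigid}
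\pr{m'}\cdot\ge\pr m\cdot\ \text{ on }\NN\quad\Longrightarrow\quad m'=m.
\end{equation}

By \cite[Proposition 4.10 and Definition 6.3]{EHM1}, a detropicalization of $\MM$ over a field $\K$ is a Noetherian $\K$-domain $\Aa$ of dimension $r$ with a valuation $\nu$ whose values are finite minima of the functions $\pr m\cdot$, such that every $\pr m\cdot$ is a value. As in \cite[Section 4]{EHM2}, we work with convex adapted bases indexed by $\MM$.

\begin{definition}
A \textbf{based detropicalization} of $\MM$ over $\K$ is a commutative $\K$-domain $\Aa$ with a basis $\{b_m\}_{m\in\MM}$ such that, for every $n\in\NN$, the function
\begin{equation}\label{eq:vn}
v_n\Big(\sum c_mb_m\Big):=\min\{\pr mn\mid c_m\ne0\}
\end{equation}
is a valuation.
\end{definition}

Lemma~\ref{lem:tori} will show that such an algebra is finitely generated of dimension $r$. The converse is as follows.

\begin{lemma}\label{lem:automatic}
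A finitely generated detropicalization over an algebraically closed field is based.
\end{lemma}

\begin{proof}
Choose $b_m$ with $\nu(b_m)=\pr m\cdot$. By (D2), the $n\in\NN_\R$ for which $\pr\cdot n$ is injective on $\MM$ are dense. For such $n$ the real valuation $\nu(\cdot)(n)$ takes distinct values on the $b_m$. So the $b_m$ are linearly independent, and on their span $\nu(\cdot)(n)$ is given by \eqref{eq:vn}. By continuity this holds for all $n$.

For $f\ne0$, the set $S=\{m\mid\pr m\cdot\ge\nu(f)\}$ is finite by \eqref{eq:negative} and (D2). For $n$ as above, $\nu(\cdot)(n)$ has rational rank $r$, so its residue field is $\K$ by Abhyankar's inequality. It takes at most $|S|$ finite values on the space $\{g\mid\nu(g)\ge\nu(f)\}$. Hence this space has dimension at most $|S|$ and is spanned by the $b_m$ with $m\in S$.
\end{proof}

Being a based detropicalization is a condition on structure constants. The necessity of (b) below is \cite[Lemma 4.8]{EHM2}.

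\begin{lemma}\label{lem:criterion}
A commutative $\K$-algebra with basis $\{b_m\}_{m\in\MM}$ is a based detropicalization if and only if, for all $m,m'$,
\begin{itemize}
\item[(a)] every $b_{m''}$ occurring in $b_mb_{m'}$ satisfies $\pr{m''}\cdot\ge\pr m\cdot+\pr{m'}\cdot$, and
\item[(b)] $b_{m+_\alpha m'}$ occurs in $b_mb_{m'}$ for every chart $\alpha$ of $\MM$.
\end{itemize}
In particular, the notion is preserved by field extension.
\end{lemma}

\begin{proof}
Let $C_\alpha\subset\NN_\R$ be the cone of the chart $\alpha$. By (D2), a general $n\in C_\alpha\cap\NN$ separates any given finite subset of $\MM$.

Suppose the $v_n$ are valuations. Then (a) is clear. For $n\in C_\alpha$ we have $v_n(b_mb_{m'})=\pr{m+_\alpha m'}n$, and a general choice of $n$ gives (b).

Conversely, let $f,g\ne0$, and let $n\in C_\alpha\cap\NN$ separate the indices occurring in $f$ and $g$. Let $m,m'$ be the indices attaining $v_n(f),v_n(g)$. By (a), the only term of $fg$ that can contribute to $b_{m+_\alpha m'}$ is $b_mb_{m'}$, and by (b) it does. So $fg\ne0$ and $v_n(fg)=v_n(f)+v_n(g)$. By continuity and homogeneity this holds for all $n$.
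\end{proof}

\begin{definition}
A \textbf{positive form} of $\MM$ is a commutative ring with a $\Z$-basis $\{b_m\}_{m\in\MM}$ and non-negative structure constants which satisfies (a), and satisfies (b) with coefficient $1$.
\end{definition}

A positive form gives a based detropicalization over every field. Next we find open tori. For a torus $T=\Spec\K[x_1^{\pm1},\dots,x_r^{\pm1}]$ and $n\in\Z^r$, the \textbf{toric valuation} of weight $n$ sends a Laurent polynomial to the least $n$-degree of its monomials.

\begin{lemma}\label{lem:tori}
Let $\Aa$ be a based detropicalization of $\MM$. Let $m_1,\dots,m_r\in C_\gamma\cap\MM$ be a lattice basis and put $x_i=b_{m_i}$. Then $\Aa$ is finitely generated, and $\Aa[(x_1\cdots x_r)^{-1}]$ is the Laurent polynomial ring in the $x_i$. The toric valuations of this open torus $T_\gamma\subset\Spec\Aa$ are exactly the $v_n$, $n\in\NN$.
\end{lemma}

\begin{proof}
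By \eqref{eq:rigid} we have $1\in\K^*b_0$, and $b_mb_{m'}\in\K^*b_{m+m'}$ whenever $m,m'$ lie in a common cone. Gordan's lemma now gives finite generation. The monomials in the $x_i$ with non-negative exponents are multiples of distinct basis elements. So the $x_i$ are algebraically independent, and $v_n$ restricts to the toric valuation of weight $(\pr{m_i}n)_i$. By (D2) each weight occurs once.

Put $m_0=\sum m_i$. If $b_{m''}$ occurs in $b_mb_{km_0}$, then Lemma~\ref{lem:criterion}(a) and \eqref{eq:negative} give
\[
\pr mn\le\pr{m''}n-k\pr{m_0}n\le-\pr m{-_\gamma n}\quad\text{for all }n.
\]
Taking $n\in C_\alpha$ shows that $m''$ stays at bounded distance from $km_0$ in the chart $\alpha$. For large $k$ it therefore lies in the monoid generated by the $m_i$. Hence $b_m(x_1\cdots x_r)^k$ is a polynomial in the $x_i$.
\end{proof}

\subsection{Crepant divisors}

From now on $\K$ is algebraically closed, of any characteristic. We fix a torus $T$ with coordinates $x_1,\dots,x_r$, write $v_n$ ($n\in\Z^r$) for its toric valuations, and put $\omega=d\log x_1\wedge\dots\wedge d\log x_r$. The next definition is the valuative form of the blow-ups used in \cite{GHK2}.

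\begin{definition}
An \textbf{elementary pair} $E=(e,H)$ consists of a non-zero $e\in\Z^r$ and an irreducible hypersurface $H\subset T$ whose reduced equation $h$ can be chosen homogeneous of $e$-degree $0$. For a Laurent polynomial $f=\sum_jf_j$, decomposed by $e$-degree, we set
\begin{equation}\label{eq:ordE}
\ord_E f:=\min_j\,(j+\ord_Hf_j).
\end{equation}
We write $e_E,H_E,h_E$ for the data of $E$.
\end{definition}

After a monomial change of coordinates, $e=(d,0,\dots,0)$ with $d>0$, and $h$ does not involve $x_1$. Let $T_E$ be the torus with coordinates $w=x_1/h^d,x_2,\dots,x_r$. It is birational to $T$ and has the same volume form up to sign. Expanding in powers of $w$ shows that $\ord_E$ is the order of vanishing along $\{h=0\}\subset T_E$. In particular $\ord_E$ is a valuation, and it determines $E$.

For derivations $\xi=(\xi_1,\dots,\xi_r)$ we write $\omega(\xi)=\det(\xi_ix_j/x_j)$. The following is a standard discrepancy computation.

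\begin{lemma}\label{lem:discrepancy}
Let $\OO\supset\K$ be a discrete valuation ring with valuation $\ord$, whose fraction field contains $\K(T)$. Let $\xi_1,\dots,\xi_r$ be $\K$-derivations $\OO\to\OO$.
\begin{enumerate}
\item We have $\ord\omega(\xi)\ge-1$.
\item If $\ord$ has a center of codimension $c$ on $T$, then $\ord\omega(\xi)\ge\max(0,c-1)$.
\item If $\ord|_{\K(T)}$ is not $v_n$ for any $n\ne0$, then $\ord\omega(\xi)\ge0$. If moreover equality holds and $\ord$ has no center on $T$, then $\ord|_{\K(T)}=\ord_E$ for an elementary pair $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\varpi$ is a uniformizer, then $\xi_ig/g\in\ord(g)\,\xi_i\varpi/\varpi+\OO$. This proves (1). It also shows that for non-zero $g_1,\dots,g_r\in\OO$ and any $c$,
\begin{equation}\label{eq:estimate}
\ord\det(\xi_ig_j)\ge\ord g_1+\dots+\ord g_c-1.
\end{equation}
For (2), take local coordinates $g_j$ at a general point of the center such that $g_1,\dots,g_c$ cut out the center.

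For (3) we may assume that $e=(\ord x_i)_i$ equals $(d,0,\dots,0)$ with $d>0$. The center of $\ord$ on $\A^1\times\mathbb G_m^{r-1}$ is $\{0\}\times S$, and $S$ is a proper subvariety since $\ord\ne v_e$. Take $g_1=x_1$ and let $g_2,\dots,g_c$ be local coordinates cutting out $S$. Then \eqref{eq:estimate} gives $\ord\omega(\xi)\ge\sum_{j=2}^c\ord g_j-1\ge0$. Equality forces $S$ to be a hypersurface whose equation $h$ has order $1$. This defines a pair $E$ with $\ord w=0$. So $\ord$ has a center on $T_E$, contained in $\{h=0\}$. By (2) for $T_E$ this center is a divisor, and hence $\ord=\ord_E$.
\end{proof}

Now let $U=\Spec\Aa$ be an irreducible affine variety containing $T$ as an open subset. Our standing hypothesis is:
\begin{equation}\tag{$*$}\label{eq:star}
\text{for every non-zero $n\in\Z^r$ there is $f\in\Aa$ with $v_n(f)<0$.}
\end{equation}
If $f_1,\dots,f_l$ generate $\Aa$, then \eqref{eq:star} says that the polyhedra $\{n\mid v_n(f_i)\ge-C\text{ for all }i\}$ are bounded.

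\begin{definition}
A \textbf{crepant divisor} is an elementary pair $E$ with $\ord_E\ge0$ on $\Aa$. We write $\EE$ for the set of crepant divisors.
\end{definition}

Suppose that $U$ has canonical singularities and that $\omega$ is a volume form on its smooth locus. Then \eqref{eq:star} holds, because $\omega$ has a pole along each toric divisor and along no divisor over $U$. By Lemma~\ref{lem:discrepancy}, $\EE$ is then the set of divisors of discrepancy $0$ with center in $U\setminus T$. If $U$ is smooth, these are the components of $U\setminus T$. In what follows we assume only \eqref{eq:star}.

\begin{lemma}
The set $\EE$ is finite.
\end{lemma}

\begin{proof}
For $(e,H)\in\EE$, formula \eqref{eq:ordE} gives $v_e(f_i)+\ord_H(\mathrm{in}_ef_i)\ge0$. The generators $f_i$ have only finitely many initial forms $\mathrm{in}_ef_i$, so the second term is bounded, and $e$ lies in a bounded polyhedron. Moreover $v_e(f_i)<0$ for some $i$, so $H$ is a component of the zero set of one of these initial forms.
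\end{proof}

\begin{lemma}\label{lem:secondtorus}
Let $T'\subset U$ be an open torus with the same set of toric valuations as $T$. Then the valuations $\ord_E$, $E\in\EE$, that have a center on $T'$ are exactly the orders of vanishing along the prime divisors of $T'$ lying outside $T$.
\end{lemma}

\begin{proof}
Let $\omega'$ be the volume form of $T'$. A prime divisor of $T$ does not define a toric valuation. So Lemma~\ref{lem:discrepancy}(3) for $T'$, with $\xi_i=x_i\partial/\partial x_i$, shows that $\omega'/\omega$ is regular on $T$. Replacing $\xi_1$ by $\partial/\partial x_1$ and using part (1), we get $v_n(\omega'/\omega)\ge0$ for $n=(1,0,\dots,0)$. By a change of coordinates this holds for all $n$, so $\omega'/\omega$ is constant.

For a prime divisor of $T'$ outside $T$, now apply part (3) with the invariant vector fields of $T'$. Conversely, if $\ord_E$ has a center on $T'$, apply part (2) for $T'$ with the invariant vector fields of $T_E$. It shows that the center is a divisor, which lies outside $T$ since $e_E\ne0$.
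\end{proof}

\section{Construction of the mirror algebra}\label{sec:construction}

In this section we construct $R(U)$. The idea is to parametrize germs of curves in $U$ by the points where they go to infinity and the points where they cross crepant divisors.

\subsection{Preliminary notation and definitions}

For a function $g$ and $e\in\Z^r$ we write $g^e=(g^{e_1},\dots,g^{e_r})$, and we multiply $r$-tuples componentwise. For $\beta\in\Z_{\ge0}^\EE$ put $|\beta|=\sum\beta_E$ and $e(\beta)=\sum\beta_Ee_E$. Fix $\bn=(n_1,\dots,n_k)\in(\Z^r)^k$, put $|\bn|=\sum n_a$, and fix an integer $D\ge k+|\beta|$. Let $W$ be the space of triples $(z,P,u)$, where
\begin{itemize}
\item $z=(z_1,\dots,z_k)\in\A^k$;
\item $P=(P_E)_{E\in\EE}$, with $P_E(t)$ monic of degree $\beta_E$;
\item $u=(u_1,\dots,u_r)$, with $u_i(t)$ of degree less than $D$ and coprime to $Q:=\prod_a(t-z_a)\prod_EP_E$.
\end{itemize}
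This is a principal open subset of an affine space. A point of $W$ defines the rational curve
\begin{equation}\label{eq:curve}
x(t)=u(t)\prod_a(t-z_a)^{n_a}\prod_EP_E(t)^{e_E}
\end{equation}
in $T$. Suppose $Q$ has simple roots. Since $h_E$ has $e_E$-degree $0$, the function $h_E(x(t))$ is regular at the roots of $P_E$.

\begin{definition}
A geometric point of $W$ is \textbf{admissible} if $Q$ has simple roots and, for every $E$, the function $h_E(x(t))$ vanishes at the roots of $P_E$. We let $Z(\bn;\beta)\subset W$ be the closure of the admissible locus, with its reduced structure. For $k\ge1$ we let $\Delta\subset W$ be the locus where $z_1=\dots=z_k$ and $P_E=(t-z_1)^{\beta_E}$ for all $E$.
\end{definition}

Order the roots $p_j$ of the $P_E$. The condition at $p_j$ says that $u(p_j)$ lies in a translate of $H_E$, and the values $u(p_j)$ can be prescribed independently. Hence $Z(\bn;\beta)$ is irreducible of dimension $k+rD$. The locus $\Delta$ is irreducible of dimension $1+rD$.

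\begin{definition}
Let $c_\beta(n_1,n_2)\in\Z_{\ge0}$ be the multiplicity of $\Delta$ in the divisor of $z_1-z_2$ on $Z=Z(n_1,n_2;\beta)$. That is, it is the length of $\OO_{Z,\Delta}/(z_1-z_2)$ if $\Delta\subset Z$, and $0$ otherwise. With variables $q=(q_E)_{E\in\EE}$, we set
\begin{equation}\label{eq:product}
\theta_{n_1}\theta_{n_2}:=\sum_\beta c_\beta(n_1,n_2)\,q^\beta\,\theta_{n_1+n_2+e(\beta)}.
\end{equation}
\end{definition}

Admissibility depends on $u$ only modulo $Q$, and reduction modulo $Q$ is an affine space bundle over the space with $D=\deg Q$. So $c_\beta(n_1,n_2)$ does not depend on $D$. For now we regard \eqref{eq:product} as a power series in $q$.

\subsection{The product is associative}

For $\beta=\beta'+\beta''$, let $\iota_{\beta'}$ be the closed embedding which repeats the marked point $z_1$ and multiplies each $P_E$ by $(t-z_1)^{\beta'_E}$. The same $D$ is used on both sides.

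\begin{proposition}\label{prop:fusion}
For $k\ge2$, the divisor of $z_1-z_2$ on $Z=Z(\bn;\beta)$ is
\[
\sum_{\beta'+\beta''=\beta}c_{\beta'}(n_1,n_2)\;\iota_{\beta'}\,Z\big(n_1+n_2+e(\beta'),n_3,\dots,n_k;\beta''\big).
\]
\end{proposition}

\begin{proof}
We first show that $Z$ factors where the roots of $Q$ split into two groups. Fix $I\subset\{1,\dots,k\}$ and $\beta=\beta'+\beta''$. Let $Z'\subset W'$ be the spaces attached to $(n_a)_{a\in I}$ and $\beta'$, and let $Z''\subset W''$ be those attached to $(n_a)_{a\notin I}$ and $\beta''$, each with its smallest degree bound. Let $\widetilde W$ be the space of $(z,P',P'',u)$ such that $Q',Q''$ are coprime to each other and to the $u_i$, where $\deg u_i<D$.

Multiplying $P'$ and $P''$ gives an \'etale map $\varphi\colon\widetilde W\to W$. Write the curve \eqref{eq:curve} as $u\,\Pi'\,\Pi''$, where $\Pi'$ and $\Pi''$ collect the factors belonging to the two groups. Define $\rho\colon\widetilde W\to W'\times W''$ by
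\[
u'=u\,\Pi''\bmod Q',\qquad u''=u\,\Pi'\bmod Q''.
\]
By the Chinese remainder theorem, $\rho$ is an affine space bundle over the open set where $Q',Q''$ are coprime. A point has admissible image under $\varphi$ exactly when both components of its image under $\rho$ are admissible. Smooth pullback commutes with closure and preserves reducedness, so as schemes
\begin{equation}\label{eq:factor}
\varphi^{-1}(Z)=\rho^{-1}(Z'\times Z'').
\end{equation}

Take $I=\{1,2\}$ and let $\Delta'\subset W'$ be the collapsed locus. The variety $\rho^{-1}(\Delta'\times Z'')$ is irreducible. Comparing admissible points, we see that the closure of its image under $\varphi$ is the subvariety indexed by $\beta'$ in the statement. By \eqref{eq:factor}, the multiplicity of $z_1-z_2$ along it is $c_{\beta'}(n_1,n_2)$. Different $\beta'$ give different subvarieties, since $\beta'_E$ is the generic order of $P_E$ at $z_1$.

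It remains to exclude other components. Let $G$ be a component of the divisor, so that $\dim G=k-1+rD$. On a dense open subset of $G$, the set $I=\{a\mid z_a=z_1\}$ and the orders $\beta'_E$ of the $P_E$ at $z_1$ are constant. By \eqref{eq:factor}, this open subset lifts to $\rho^{-1}(\Delta'\times Z'')$, which has dimension $1+(k-|I|)+rD$. Hence $|I|=2$, and $G$ is one of the subvarieties above.
\end{proof}

We will use the associativity formula for multiplicities \cite{Lech}. If two sequences $\mathbf f,\mathbf g$ together form a system of parameters in a local ring $\OO$ of a variety, then
\begin{equation}\label{eq:lech}
\mult(\mathbf f,\mathbf g;\OO)=\sum_{\mathfrak p}\mult(\mathbf f;\OO_{\mathfrak p})\,\mult(\mathbf g;\OO/\mathfrak p),
\end{equation}
where $\mathfrak p$ runs over the minimal primes of $(\mathbf f)$. The left side depends only on the ideal $(\mathbf f,\mathbf g)$.

\begin{proposition}
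The product \eqref{eq:product} is commutative and associative with unit $\theta_0$, and $\theta_{n_1}\theta_{n_2}\equiv\theta_{n_1+n_2}$ modulo $(q)$.
\end{proposition}

\begin{proof}
Commutativity is clear, and $c_0=1$ because $Z(n_1,n_2;0)=W$. The variety $Z(0,n;\beta)$ is open in $\A^1\times Z(n;\beta)$. So its divisor $\{z_1=z_2\}$ is $Z(n;\beta)$, which equals $\Delta$ only if $\beta=0$. Thus $\theta_0$ is the unit.

Let $c_\beta(\bn)$ be the coefficient of $q^\beta\theta_{|\bn|+e(\beta)}$ in the product $\theta_{n_1}\cdots\theta_{n_k}$, taken from left to right. Cut $Z=Z(\bn;\beta)$ successively by $z_1-z_2,\dots,z_{k-1}-z_k$. By Proposition~\ref{prop:fusion}, the resulting cycle is
\begin{equation}\label{eq:iterated}
\sum_{\beta'+\beta''=\beta}c_{\beta'}(\bn)\;\iota_{\beta'}\,Z\big(|\bn|+e(\beta');\beta''\big).
\end{equation}
The term with $\beta''=0$ is $c_\beta(\bn)\Delta$. So by \eqref{eq:lech}, $c_\beta(\bn)$ is the multiplicity of the ideal $(z_a-z_b)_{a,b}$ in $\OO_{Z,\Delta}$, or $0$ if $\Delta\not\subset Z$. This is symmetric in $n_1,\dots,n_k$. The case $k=3$ gives associativity.
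\end{proof}

\subsection{The mirror algebra is finitely generated}

The next lemma shows that functions on $U$ bound the product.

\begin{lemma}\label{lem:convexity}
Let $f\in\K[T]$ be non-zero. On $Z=Z(\bn;\beta)$ we have
\[
f(x(t))\in\prod_a(t-z_a)^{v_{n_a}(f)}\prod_EP_E^{\ord_Ef}\cdot\OO(Z)\big[t,(u_1\cdots u_r)^{-1}\big].
\]
If $c_\beta(n_1,n_2)\ne0$ and $n=n_1+n_2+e(\beta)$, then
\begin{equation}\label{eq:convexity}
v_n(f)\ge v_{n_1}(f)+v_{n_2}(f)+\sum_E\beta_E\ord_Ef.
\end{equation}
\end{lemma}

\begin{proof}
At an admissible point, $f(x(t))$ has order at least $v_{n_a}(f)$ at $z_a$. By \eqref{eq:ordE} it has order at least $\ord_Ef$ at each root of $P_E$. Divide $f(x(t))$ by the displayed product and write the quotient as $G/(Qu_1\cdots u_r)^j$ with $G\in\OO(Z)[t]$. The remainder of $G$ modulo the monic polynomial $Q^j$ vanishes at all admissible points, hence identically. This proves the first claim. For the second, restrict to the generic point of $\Delta$. There $x(t)=(t-z_1)^nu(t)$ with $u(z_1)$ generic, so $f(x(t))$ has order $v_n(f)$ at $z_1$.
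\end{proof}

\begin{theorem}\label{thm:algebra}
The sum \eqref{eq:product} is finite. It makes $R(U):=\bigoplus_{n\in\Z^r}\Z[q]\,\theta_n$ a finitely generated commutative ring, which we call the \textbf{mirror algebra} of $T\subset U$.
\end{theorem}

\begin{proof}
Let $f_1,\dots,f_l$ generate $\Aa$, and let $f_0\in\Aa$ be non-zero and vanish on $U\setminus T$. Then $\ord_Ef_0\ge1$ for all $E\in\EE$. Inequality \eqref{eq:convexity} for $f_1,\dots,f_l$ confines $n$ to a finite set, and for $f_0$ it then bounds $|\beta|$.

Write $n'\succ n$ if $v_{n'}(f_i)\ge v_n(f_i)$ for all $i$, with strict inequality for $i=0$. This relation is transitive, and each $n$ has finitely many $n'\succ n$. Choose a complete rational fan on whose cones all the functions $n\mapsto v_n(f_i)$ are linear, and finite generating sets for the monoids of lattice points of its cones. Write $n=n_1+\dots+n_k$ with generators $n_a$ of one cone. By \eqref{eq:convexity}, $\theta_{n_1}\cdots\theta_{n_k}-\theta_n$ is a combination of $\theta_{n'}$ with $n'\succ n$. By induction, the $\theta$'s of the chosen generators generate $R(U)$ over $\Z[q]$.
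\end{proof}

\section{Detropicalizations of the strict dual}\label{sec:detrop}

In this section we prove the Main Theorem. Inequality \eqref{eq:convexity} will give condition (a) of Lemma~\ref{lem:criterion}. For condition (b) we must show that $R(U)$, although built from $T$, also sees the addition law of every other torus.

\begin{proposition}\label{prop:othertorus}
Let $T'\subset U$ be an open torus with coordinates $y_1,\dots,y_r$ and the same set of toric valuations as $T$. Assume that all $x_i$ and $y_i$ lie in $\Aa$. If $v_n(y_i)=v_{n_1}(y_i)+v_{n_2}(y_i)$ for all $i$, then the coefficient of $\theta_n$ in $\theta_{n_1}\theta_{n_2}$ is a single monomial $q^\beta$.
\end{proposition}

\begin{proof}
Let $\EE'\subset\EE$ be the set of crepant divisors with a center on $T'$. By Lemma~\ref{lem:secondtorus} these are the prime divisors of $T'$ outside $T$; let $g_E\in\K[T']$ be their equations. Since $x_i$ is a unit on $T$,
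\begin{equation}\label{eq:xy}
x_i=(\text{constant})\cdot(\text{monomial in }y)\cdot\prod_{E\in\EE'}g_E^{(e_E)_i}.
\end{equation}
Put $\beta_E=v_n(g_E)-v_{n_1}(g_E)-v_{n_2}(g_E)$ for $E\in\EE'$, and $\beta_E=0$ otherwise. The three valuations are toric for $T'$ and their weights add, so $\beta_E\ge0$. By \eqref{eq:xy}, $n=n_1+n_2+e(\beta)$.

We will twice use the following observation. Suppose a curve has the form
\begin{equation}\label{eq:ycurve}
y_i(t)=(t-z_1)^{v_{n_1}(y_i)}(t-z_2)^{v_{n_2}(y_i)}\,Y_i,
\end{equation}
where the $Y_i$ are units of a ring $B$. Set $G_E=g_E(y(t))(t-z_1)^{-v_{n_1}(g_E)}(t-z_2)^{-v_{n_2}(g_E)}$. Expanding $g_E$ in monomials gives
\begin{equation}\label{eq:GE}
G_E\in(t-z_1,t-z_2)^{\beta_E}\subset B.
\end{equation}

\emph{Step 1: if $e(\beta')=e(\beta)$ and $c_{\beta'}(n_1,n_2)\ne0$, then $\beta'=\beta$ and $c_\beta(n_1,n_2)=1$.}
Let $(\OO,\fm)$ be the local ring of $Z(n_1,n_2;\beta')$ at $\Delta$, and let $B=\OO[t]_{(\fm,t-z_1)}$. By Lemma~\ref{lem:convexity}, \eqref{eq:ycurve} holds with elements $Y_i\in B$ divisible by $\prod_EP_E^{\ord_Ey_i}$. Modulo $\fm$, the order of $y_i(t)$ at $z_1$ is $v_n(y_i)$, so $Y_i$ is a unit. Hence $\beta'_E\ne0$ forces $\ord_Ey_i=0$ for all $i$, that is, $E\in\EE'$.

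For $E\in\EE'$ we have $\ord_Eg_E=1$, and the product of $g_E$ with a suitable monomial in $y$ lies in $\Aa$. So Lemma~\ref{lem:convexity} shows that $P_E$ divides $G_E$ in $B$. Modulo $\fm$ their orders at $z_1$ are $\beta'_E$ and $\beta_E$, so $\beta'_E\le\beta_E$. Since $x_i\in\Aa$, the vectors $e_E$ are non-zero with non-negative entries. Therefore $e(\beta')=e(\beta)$ gives $\beta'=\beta$, and $G_E$ is $P_E$ times a unit.

By \eqref{eq:GE}, $P_E$ is now divisible by $(t-z_1)^{\beta_E}$ modulo $z_1-z_2$. Both polynomials are monic of the same degree, so they agree modulo $z_1-z_2$. But $\fm$ is generated by $z_1-z_2$ and the coefficients of the $P_E-(t-z_1)^{\beta_E}$. Thus $\fm=(z_1-z_2)$, and the multiplicity is $1$.

\emph{Step 2: $\Delta\subset Z(n_1,n_2;\beta)$.}
Take $D=2+|\beta|$ and a general closed point of $\Delta$. After translating $t$, its curve is $t^nu(t)$. Along this curve $y_i=t^{v_n(y_i)}Y_i^0(t)$ with $Y_i^0$ a unit at $0$, and $g_E$ has order $v_n(g_E)$ at $0$. Let $\Lambda=\K[[s,\lambda_1,\dots,\lambda_r,\mu_1,\dots,\mu_r]]$ and $B=\Lambda[t]_{(\fm_\Lambda,t)}$. Deform the curve by \eqref{eq:ycurve}, with
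\[
z_1=0,\qquad z_2=s,\qquad Y_i=Y_i^0(t)(1+\lambda_i+\mu_it).
\]
By Weierstrass preparation, $G_E$ is a unit of $B$ times a monic $P_E\in\Lambda[t]$ which reduces to $t^{\beta_E}$. By \eqref{eq:xy} the deformed curve has the form \eqref{eq:curve}, with $u$ replaced by a tuple $\tilde u$ of units of $B$ which reduces to $u$. Taking the remainder of $\tilde u$ modulo $Q$, we obtain a map $\Spec\Lambda\to W$ sending the closed point to the chosen point of $\Delta$.

It suffices to show that the geometric generic point is admissible. The leading coefficients of $y(t)$ at $0$ and at $s$ are generic, so $G_E$ does not vanish there. Thus the roots of $P_E$ are points where the curve meets $\{g_E=0\}\subset T'$. For fixed $s$ and fixed $p\ne0,s$ with $Y^0(p)\in T'$, the pair $(y(p),y'(p))$ is an invertible affine function of $(\lambda,\mu)$. By a dimension count, the generic curve therefore meets $T'\setminus T$ transversally and avoids any given subset of codimension $2$ in $T'$. So $Q$ has simple roots, and we may assume that $h_E$ is regular at $y(p)$ for each root $p$ of $P_E$. It vanishes there because $\ord_Eh_E=1$.
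\end{proof}

\begin{theorem}\label{thm:main}
Let $(\MM,\NN)$ be a strict dual pair of finite polyptych lattices over $\Z$, and let $\Aa$ be a based detropicalization of $\MM$ over some field. Extend scalars to an algebraic closure, put $U=\Spec\Aa$, and let $T$ be one of the tori of Lemma~\ref{lem:tori}, so that $\Z^r$ is identified with $\NN$. Then:
\begin{enumerate}
\item specializing the $q_E$ to non-zero elements of any field turns $R(U)$ into a based detropicalization of $\NN$;
\item specializing all $q_E$ to $1\in\Z$ gives a positive form of $\NN$;
\item $\MM$ also has a positive form.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{eq:rigid} for $\NN$, every $n\ne0$ has $v_n(b_m)=\pr mn<0$ for some $m$. So \eqref{eq:star} holds and $R(U)$ is defined. We check the conditions of Lemma~\ref{lem:criterion} for $\NN$. Inequality \eqref{eq:convexity} for $f=b_m$ gives (a). For (b), let $\gamma$ be a chart of $\NN$ and let $n=n_1+_\gamma n_2$. The coordinates $y_i$ of $T_\gamma$ are basis elements with indices in $C_\gamma$, so $v_n(y_i)=v_{n_1}(y_i)+v_{n_2}(y_i)$ by (D2). By Lemma~\ref{lem:tori} and Proposition~\ref{prop:othertorus}, the coefficient of $\theta_n$ in $\theta_{n_1}\theta_{n_2}$ is a monomial $q^\beta$. This proves (1) and (2). For (3), apply (2) to the pair $(\NN,\MM)$ and a detropicalization given by (1).
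\end{proof}

In particular, the main theorem of \cite{EHM2} needs a detropicalization for only one member of each input pair. We also obtain a positive Laurent phenomenon.

\begin{corollary}
If one member of a strict dual pair has a based detropicalization, then each member has one over $\mathbb Q$ in which every basis element is a Laurent polynomial with non-negative integer coefficients on each torus of Lemma~\ref{lem:tori}.
\end{corollary}

\begin{proof}
In a positive form, $b_mb_{m'}=b_{m+m'}$ for $m,m'$ in a common cone. The proof of Lemma~\ref{lem:tori} then writes $b_m(x_1\cdots x_r)^k$ as a polynomial in the $x_i$ whose coefficients are structure constants.
\end{proof}

\section{The mirror algebra counts rational curves}\label{sec:curves}

In this section we justify the name of $R(U)$. We assume that $\K$ has characteristic zero, and $T\subset U$ is any pair satisfying \eqref{eq:star}.

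Fix $\bn=(n_1,\dots,n_k)$ with $k\ge1$. Let $\Omega$ be an algebraic closure of the rational function field $\K(z_1,\dots,z_k,\eta_1,\dots,\eta_r)$, so that $\eta\in T(\Omega)$ is a generic point of $U$.

\begin{definition}
Let $\CC(\bn)$ be the set of morphisms $x\colon\mathbb P^1_\Omega\setminus\{z_1,\dots,z_k\}\to U$ with $x(\infty)=\eta$ such that $(x_1(t),\dots,x_r(t))$ has order $n_a$ at $z_a$ for each $a$.
\end{definition}

Let $\xi_i$ be the derivation $\eta_i\partial/\partial\eta_i$ of $\Omega$, extended by $\xi_it=0$. These derivations play the part of the freeness of general curves in \cite{KY}.

\begin{lemma}\label{lem:free}
For $x\in\CC(\bn)$ we have $\omega(\xi)=1$ in $\Omega(t)$. At each point $p$ with $x(p)\in U\setminus T$, the order at $p$ restricts on $\K(T)$ to $\ord_E$ for some $E\in\EE$.
\end{lemma}

\begin{proof}
Since $x(\infty)$ is generic, $x$ embeds $\K(T)$ in $\Omega(t)$. The function $\omega(\xi)$ is regular at $z_a$, because the $\xi_i$ kill $t-z_a$, and it has value $1$ at $\infty$. At every other point the induced valuation has a center on $U$, so $\omega(\xi)$ is regular there by \eqref{eq:star} and Lemma~\ref{lem:discrepancy}(3). Hence $\omega(\xi)=1$, and the equality case of the same lemma gives the second claim.
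\end{proof}

Let $\beta(x)_E$ be the number of points of type $E$, and let $\CC_\beta(\bn)$ be the set of curves with $\beta(x)=\beta$. This set is empty unless $|\bn|+e(\beta)=0$, which we now assume. Collecting the points of type $E$ into a polynomial $P_E$ writes $x$ in the form \eqref{eq:curve} with $u=\eta$. Conversely, an admissible point with $u=\eta$ defines a map to $U$ by Lemma~\ref{lem:convexity}. At a root of $P_E$ this map has order $e_E$ and $h_E$ vanishes, so the root has type $E$. Thus, if $\pi$ denotes the projection $(z,P,u)\mapsto(z,u)$ on $Z=Z(\bn;\beta)$, then $\CC_\beta(\bn)$ is the set of admissible $\Omega$-points of $\pi^{-1}(z,\eta)$.

\begin{lemma}\label{lem:etale}
The map $\pi$ is \'etale at every point of $\CC_\beta(\bn)$.
\end{lemma}

\begin{proof}
Order the roots $p_j$, and let $E_j$ be their types. It suffices to show that the equations $F_j=h_{E_j}(x(t))|_{t=p_j}$ have invertible Jacobian with respect to the $p_j$. Let $\delta=\sum\delta_j\partial/\partial p_j$ lie in its kernel. Then $\delta$ defines a derivation $\K(T)\to\Omega(t)$, with $\delta\log x=-\sum_j\delta_je_{E_j}/(t-p_j)$. Since $\omega(\xi)=1$, Cramer's rule gives $\delta=\sum\psi_i\xi_i$ on $\K(T)$, with $\psi_i=\omega(\xi_1,\dots,\delta,\dots,\xi_r)$. The $\psi_i$ vanish at $\infty$ and are regular away from the $p_j$.

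At $p_j$ use the coordinates $w=x_1/h^d,x_2,\dots,x_r$ of $T_{E_j}$, which are units at $p_j$ by Lemma~\ref{lem:free}. The function $h(x(t))$ has a simple zero at $p_j$, and $\delta F_j=0$ says that $\delta\log h$ has polar part $-\delta_j/(t-p_j)$. So $\delta\log w$ is regular at $p_j$, as are $\delta\log x_2,\dots,\delta\log x_r$. Hence the $\psi_i$ are regular everywhere, and so they vanish. Thus $\delta=0$.
\end{proof}

The next lemma takes the place of properness of a space of stable maps.

\begin{lemma}\label{lem:nocollision}
Every $\Omega$-point of $\pi^{-1}(z,\eta)$ is admissible.
\end{lemma}

\begin{proof}
Choose an arc $\Spec\Omega[[s]]\to Z$ through the given point whose generic point is admissible. After extracting a root of $s$, all roots $p_j$ lie in $\Omega[[s]]$. The coordinates $z_a$ and $u_i(0)$ of the arc are algebraically independent over $\K$ modulo $s$. So by Hensel's lemma we may choose the coefficient field $\Omega\subset\Omega[[s]]$ to contain them.

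Let $B=\Omega[[s]][t,(u_1\cdots u_r)^{-1}]$. This ring is factorial, and $B/sB=\Omega[t]$ because $u\equiv\eta$ modulo $s$. The curve $x(t)$ reduces modulo $s$ to a curve with value $\eta$ at $\infty$, so $\K(T)$ embeds in the fraction field of $B$. The $\xi_i$, acting on coefficients, and $\partial=\partial/\partial s$ are derivations of $B$ which kill $t$ and the $z_a$. The value of $\omega$ on any $r$ of them can therefore have poles only along the $t-p_j$. Along $t-p_j$ the valuation is not toric, since $h_{E_j}$ has positive order. So by Lemma~\ref{lem:discrepancy}(3) all these values lie in $B$.

In particular $J=\omega(\xi)$ reduces modulo $s$ to a polynomial with value $1$ at $\infty$, so $J\equiv1$. By Cramer's rule there are $\psi_i\in B[J^{-1}]$ such that the derivation $\Theta=\partial-\sum\psi_i\xi_i$ of $B[J^{-1}]$ kills all the $x_i$. It also kills each $t-z_a$, and $\Theta s=1$. Some $x_i$ has non-zero order along $t-p_j$, so $\Theta x_i=0$ implies that $\Theta$ preserves the ideal $(t-p_j)$.

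Now let $p\ne p'$ be roots of $Q$. Then $\Theta$ descends to
\[
B[J^{-1}]/(t-p,t-p')=\Omega[s]/(s^l),\qquad l=\ord_s(p-p').
\]
If $l\ge1$, then $0=\Theta(s^l)=ls^{l-1}$ in this ring, which is false. So the roots of $Q$ remain distinct modulo $s$. The other conditions for admissibility then pass to the limit.
\end{proof}

Let $\Tr\colon R(U)\to\Z[q]$ be the coefficient of $\theta_0$.

\begin{theorem}\label{thm:frobenius}
The set $\CC(\bn)$ is finite, and
\[
\Tr(\theta_{n_1}\cdots\theta_{n_k})=\sum_{x\in\CC(\bn)}q^{\beta(x)}.
\]
The form $(f,g)\mapsto\Tr(fg)$ is non-degenerate. Hence the counts with $k=2,3$ determine the product of $R(U)$.
\end{theorem}

\begin{proof}
Fix $\beta$ with $|\bn|+e(\beta)=0$, and take $D$ large. We show that $c_\beta(\bn)=|\CC_\beta(\bn)|$; finiteness then follows from Theorem~\ref{thm:algebra}. Replace $Z$ by its generic fibre over $u(0)=\eta$, which is a variety over $\K(\eta)$. Let $u_+$ be the list of non-constant coefficients of $u$, and let $X=Z\cap\{u_+=0\}$. Rescaling $t$ preserves admissibility, because $|\bn|+e(\beta)=0$. So $X$ is a closed cone, for positive weights, in the affine space of all $(z,P)$. If it is non-empty, then each of its components contains the vertex $\sigma$, where $z=0$ and $P_E=t^{\beta_E}$.

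Suppose first that $k=1$ and $\beta\ne0$. The cone $X$ is invariant under translation of $t$. If it contained $\sigma$, then a generic translate of $\sigma$ would contradict Lemma~\ref{lem:nocollision}. So $X$ is empty in this case.

For general $k$, the locus $Z\cap\{z=0\}$ is obtained by cutting \eqref{eq:iterated} with $z_1=0$. By the previous paragraph, the terms with $\beta''\ne0$ do not meet $\{u_+=0\}$. Hence $X\cap\{z=0\}\subset\{\sigma\}$. If $\sigma\notin Z$, then $X$ is empty and both numbers are zero. Otherwise $(z,u_+)$ is a system of parameters of $\OO_{Z,\sigma}$, and we compute its multiplicity from \eqref{eq:lech} in two ways.

Cutting first by $z$ gives, near $\sigma$, the cycle $c_\beta(\bn)\,(\Delta\cap\{z=0\})$. The $u_+$ are coordinates on $\Delta\cap\{z=0\}$, so the multiplicity is $c_\beta(\bn)$.

Cutting first by $u_+$ gives $X$. By the graded Nakayama lemma, $X$ is finite over the $z$-space $\A^k$. Its components $X_i$ have dimension at least $k$, so they dominate $\A^k$. By Lemmas~\ref{lem:etale} and~\ref{lem:nocollision} they occur with multiplicity $1$, and their degrees over $\A^k$ add up to $|\CC_\beta(\bn)|$. The degree of $X_i$ is $\mult(z;\OO_{X_i,\sigma})$, since $\sigma$ is a rational point and is the only point over $0$. So the multiplicity is also $|\CC_\beta(\bn)|$.

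Finally, for any finite $S\subset\Z^r$, the matrix $(\Tr(\theta_n\theta_{-n'}))_{n,n'\in S}$ is the identity modulo $(q)$. This proves non-degeneracy. It follows that $\theta_{n_1}\theta_{n_2}$ is determined by its pairings with all $\theta_{n_3}$.
\end{proof}

When $U$ is smooth and $\omega$ is a volume form on $U$, these are the curves counted in \cite{KY}, with the class of a curve recorded by its intersection numbers with the components of $U\setminus T$.

\section{Examples and Further Questions}\label{sec:examples}

The detropicalizations $\Aa_{\mathcal E}$ and $\Aa_{\mathcal F}$ of a Gorenstein PL cone extension are given in \cite{EHM2} by two symmetric formulas. For classical cones, under an irreducibility assumption, we check that our construction produces the second from the first.

\begin{example}\label{ex:cone}
For $i=1,2$ let $M_i,N_i$ be dual lattices. Let $\PP_i\subset(M_i)_\R$ be a strongly convex Gorenstein cone with inner normals $n^i_j$, and let $g_i\in M_i$ satisfy $\pr{g_i}{n^i_j}=1$ for all $j$. Then
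\[
\Aa_{\mathcal E}=\K[\PP_1\cap M_1]\otimes\K[N_2]\big/(\chi^{g_1}-F),\qquad F=\sum_j\chi^{n^2_j}.
\]
Assume that $F$ is irreducible, as it is when $\PP_2$ is an orthant. Over the smooth points of $\{F=0\}$, the variety $U=\Spec\Aa_{\mathcal E}$ has the singularities of $\Spec\K[\PP_1\cap M_1]$.

Inverting the monomials on the facet of $\PP_1$ with normal $n^1_1$ gives an open torus $T$ with cocharacter lattice $g_1^\perp\oplus M_2$. The monomials of $\K[N_2]$ are units on $U$, so a crepant divisor $E=(e,H)$ has $e\in g_1^\perp$. Then $\ord_E\chi^m=\pr m{e+(\ord_HF)\,n^1_1}$. This is non-negative on $\PP_1$ exactly when $H=\{F=0\}$ and $e+n^1_1$ lies in the convex hull of the $n^1_j$. So $\EE$ is the set of lattice points $\ell\ne n^1_1$ of this polytope.

Put $\Psi(b)=\min_j\pr b{n^2_j}$. For contact orders $(e,b)$ and $(e',b')$, the function $F(x(t))$ does not involve the $P_E$. It has $\delta=\Psi(b+b')-\Psi(b)-\Psi(b')$ simple zeros which approach the marked points as these collide. A branch of $Z$ at $\Delta$ is geometrically a choice of disjoint subsets of these zeros, of sizes $\beta_\ell$. So $c_\beta$ is a multinomial coefficient, and
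\[
\theta_{(e,b)}\theta_{(e',b')}=\theta_{(e+e',b+b')}\Big(1+\sum_\ell q_\ell\,\theta_{(\ell-n^1_1,0)}\Big)^\delta.
\]
The map $\theta_{(e,b)}\mapsto\chi^{b-\Psi(b)g_2}\otimes\chi^{e+\Psi(b)n^1_1}$ is therefore an isomorphism
\[
R(U)\cong\Z[q][\PP_2\cap M_2]\otimes\Z[N_1]\Big/\Big(\chi^{g_2}-\chi^{n^1_1}-\sum_\ell q_\ell\chi^\ell\Big).
\]
Setting $q_\ell=1$ at the normals $n^1_j$ and $q_\ell=0$ at the other lattice points gives $\Aa_{\mathcal F}$.
\end{example}

We end with three questions that our results leave open.

\begin{question}
Theorem~\ref{thm:main} can be applied twice, since it allows singular input. Is every based detropicalization of $\MM$ a fibre of the mirror family of a general fibre of its mirror family? This is the polyptych case of the double mirror conjecture \cite[Conjecture 21.4]{KWY}.
\end{question}

\begin{question}
Suppose $U$ has a crepant resolution. Does $R(U)$ agree with the formal mirror algebra of the resolution from \cite{GS,KWY} after a change of the variables $q_E$?
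\end{question}

\begin{question}
By Theorem~\ref{thm:main}, detropicalizability is equivalent to the existence of a positive form. Do the structure constants of a positive form count combinatorial objects in $\MM_\R$ that can be described without first choosing a detropicalization?
\end{question}

\end{document}
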